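\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,bm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Supp}{\operatorname{Supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Matsusaka's big theorem for Weil divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider ample $\Qq$-Cartier Weil divisors $N$ on projective varieties with rational singularities, with fixed dimension, volume and canonical degree. We prove that a bounded multiple of $N$ is very ample if and only if the $N$-degrees of curves are bounded away from zero. No bound on Cartier indices or log discrepancies is assumed. The main step is a theorem on descent to bounded models for real divisors with no integral structure. We also obtain uniform rational polytopes for ampleness.
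\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\mathbb C$.

Let $N$ be an ample divisor on a smooth projective variety $X$ of dimension $d$. Matsusaka's big theorem \cite{Mat72}, in the form due to Koll\'ar and Matsusaka \cite{KMa83}, says that $mN$ is very ample for some $m$ depending only on $d$, $N^d$ and $K_X\cdot N^{d-1}$. Versions for Cartier divisors on singular varieties go back to \cite{Kol85,Mat86}. The polarizations of birational geometry, however, are usually only $\Qq$-Cartier Weil divisors, and bounding their Cartier index is the main difficulty.

This has been done when the canonical class has a sign and the discrepancies are controlled. The main cases are stable pairs of fixed volume \cite{HMX18}, $\epsilon$-lc Fano varieties \cite{Bir21a}, and polarized $\epsilon$-lc pairs with nef log canonical class \cite{Bir23}. The problem behind these results is to decide numerically when an ample Weil divisor has a bounded very ample multiple. We know of no earlier answer, proved or conjectured, in this generality. We solve the problem for varieties with rational singularities.

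\begin{thm}\label{thm:main}
Fix a positive integer $d$ and positive real numbers $\delta,v$. There is a positive integer $m$, depending only on these numbers, with the following property.

Let $X$ be a normal projective variety of dimension $d$ with rational singularities, and $N$ an ample $\Qq$-Cartier Weil divisor on $X$ such that
\begin{equation}\label{eq:hyp}
N^d\le v,\qquad K_X\cdot N^{d-1}\le vN^d,\qquad N\cdot C\ge\delta\ \text{ for every curve }C\subset X.
\end{equation}
Then $mN$ is a very ample Cartier divisor.
\end{thm}

The first two inequalities hold once $N^d$ and $K_X\cdot N^{d-1}$ are fixed. The third is necessary, since the conclusion implies it with $\delta=1/m$. The variety $X$ need not be lc or even $\Qq$-Gorenstein.

For instance, consider canonically polarized $d$-folds with rational singularities, volume at most $v$, and no curve of degree less than $\delta$. By the theorem they form a bounded family, so their volumes form a finite set. Canonical volumes can therefore accumulate only when some curves become short, as happens with volumes and closed geodesics of hyperbolic $3$-manifolds.

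\begin{ex}\label{ex:sharp}
(1) Let $a\le b\le c$ be positive integers with $a^2+b^2+c^2=3abc$, and let $X=\Pp(a^2,b^2,c^2)$ and $N=-K_X$. Then $N^2=9$ and $K_X\cdot N=-9$, but these surfaces are unbounded. The first coordinate line has degree $3a/(bc)$.

(2) Let $X\subset\Pp^3$ be the cone over a smooth plane cubic, with hyperplane class $H$. Let $\ell_p,\ell_q$ be the rulings over two points such that $p-q$ has order $n$. Then $N=H+\ell_p-\ell_q$ is numerically equivalent to $H$ and has Cartier index $n$. So rational singularities cannot be replaced with lc singularities.
\end{ex}

Our second main result is the key to the first. Birkar \cite{Bir21b} proved that nef divisors of bounded degree descend to bounded birational models, provided that they have bounded Cartier index on some model. He also treated combinations of nef Cartier divisors with coefficients in a DCC set. See \cite{Jia26} for related results under conditions on the log canonical class. In Theorem \ref{thm:main} no index is known in advance, so we need a descent theorem without integrality. Bounded models and the degree $\deg_H$ are defined in Definition \ref{defn:model}.

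\begin{thm}\label{thm:descent}
Fix a positive integer $d$ and positive real numbers $\delta,v$. Let $W$ be a projective variety of dimension $d$, and $H$ a very ample divisor on $W$ with $H^d\le v$. Let $\phi\colon W\dashrightarrow X$ be a rational map to a projective variety, and $N$ an $\Rr$-Cartier $\Rr$-divisor on $X$ such that
$$\deg_H\phi^*N\le v\qquad\text{and}\qquad N\cdot C\ge\delta\ \text{ for every curve }C\subset X.$$
Then $\phi$ becomes a morphism on a model of $(W,H)$ that is bounded in terms of $d,\delta,v$.
\end{thm}

The proof fibers $W$, up to a generically finite map, by rational curves, and uses induction on the base. The new target is a space of stable maps. The main point is that this space again has no short curves.

As Theorem \ref{thm:descent} allows real coefficients, we also get a statement for ampleness modeled on the uniform rational polytopes of Han, Liu and Shokurov \cite{HLS19}. For $\bm a\in\Rr^r$, let $\langle\bm a\rangle$ be its rational envelope, the intersection of all affine subspaces through $\bm a$ that are defined over $\Qq$. A \emph{rational simplex around $\bm a$} is a simplex in $\langle\bm a\rangle$ with rational vertices that is a neighborhood of $\bm a$ in $\langle\bm a\rangle$.

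\begin{thm}\label{thm:polytope}
Fix $d,\delta,v$ as above and $\bm a\in\Rr_{>0}^r$. There are a rational simplex $\Delta$ around $\bm a$ and a positive integer $m$, depending only on these data, with the following property.

Let $X$ be a normal projective variety of dimension $d$ with rational singularities. Let $D_1,\dots,D_r\ge0$ be Weil divisors on $X$, and put $N(\bm u):=\sum u_jD_j$. If $N(\bm a)$ is ample and satisfies \eqref{eq:hyp}, then $mN(\bm u)$ is a very ample Cartier divisor for every vertex $\bm u$ of $\Delta$. In particular, $N(\bm u)$ is ample for all $\bm u\in\Delta$.
\end{thm}

\medskip
\noindent\textbf{Structure of the paper}. Section \ref{sec:pre} fixes terminology and states the results that we quote. Section \ref{sec:maps} bounds the degrees of curves in spaces of stable maps from below. Theorem \ref{thm:descent} is proved in Section \ref{sec:descent}, and Theorems \ref{thm:polytope} and \ref{thm:main} in Section \ref{sec:ample}.

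\section{Preliminaries}\label{sec:pre}
Varieties and curves are integral, and Weil divisors have integer coefficients. Our references for standard facts are \cite{KM98,Laz04}. A quantity is \emph{bounded} if it is bounded in terms of the constants fixed in the statement at hand.

\subsection{Divisors}

\begin{defn}
For an $\Rr$-Cartier $\Rr$-divisor $N$ on a projective scheme $X$, put
$$\sys(X,N):=\inf\{N\cdot C\mid C\subset X\text{ is a curve}\}.$$
If $X$ is a normal variety of dimension $d$, then $K_X\cdot N^{d-1}$ is computed on any resolution.
\end{defn}

We use Siu's inequality in the following form: if $A,B$ are nef $\Rr$-classes on a projective $d$-fold and $A^d>dA^{d-1}\cdot B$, then $A-B$ is big \cite[Theorem 2.2.15]{Laz04}. The next lemma is classical.

\begin{lem}\label{lem:dominate}
Let $V$ be a smooth projective $d$-fold, $H$ a very ample divisor, and $P$ a pseudo-effective $\Rr$-divisor. Then $(P\cdot H^{d-1})H-P$ is nef.
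\end{lem}
\begin{proof}
By linearity and continuity we may take $P$ to be a prime divisor, of degree $e$. Let $x\in V$. A general linear projection $p\colon V\to\Pp^d$ is finite and \'etale at $x$, and its fiber through $x$ meets $P$ at most in $x$. Hence $p^*p_*P-P\in|eH-P|$ does not contain $x$.
\end{proof}

\begin{thm}[{\cite[Theorem 1.1, in the general form of Section 4]{Bir23}}]\label{thm:birkar}
Let $Y$ be a projective $\epsilon$-lc variety of dimension $d$, where $\epsilon>0$. Let $N$ be a nef and big $\Rr$-divisor such that $N-K_Y$ is pseudo-effective. Suppose that $N=P+R$, where $P$ is a pseudo-effective Weil divisor and the non-zero coefficients of $R$ are at least $1$. Then $|mN|$ defines a birational map for some $m$ depending only on $d$ and $\epsilon$.
\end{thm}

\begin{lem}[{\cite[Lemma 3.2]{HMX13}}]\label{lem:hmx}
Let $W$ be a smooth projective $d$-fold, $H$ a very ample divisor, $A=2(2d+1)H$, and $E$ a reduced divisor. Then $E\cdot A^{d-1}\le 2^d\vol(K_W+E+A)$.
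\end{lem}

\subsection{Bounded models}

\begin{defn}\label{defn:model}
Let $W$ be a projective variety of dimension $d$, and $H$ a very ample divisor. We call $(W,H)$ \emph{bounded} if $H^d$ is bounded. A \emph{model} of $(W,H)$ consists of a birational morphism $\rho\colon W'\to W$ from a smooth projective variety and a very ample divisor $H'$ such that $H'-\rho^*H$ is nef. The model is \emph{bounded} if $(W',H')$ is.

Let $\phi\colon W\dashrightarrow X$ be a rational map to a projective variety, resolved by $p\colon Y\to W$ and $q\colon Y\to X$. For an $\Rr$-Cartier $\Rr$-divisor $N$ on $X$, put
$$\deg_H\phi^*N:=q^*N\cdot(p^*H)^{d-1}.$$
\end{defn}

\begin{lem}\label{lem:models}
Let $(W,H)$ be bounded.
\begin{enumerate}
\item Let $J\subset\Oo_W$ be a non-zero ideal such that $J(kH)$ is globally generated for a bounded $k$. Then $J$ becomes invertible on a bounded model. In particular, a rational map given by sections of $kH$ becomes a morphism on a bounded model.
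\item Let $(W',H')$ be a bounded model. There is a bounded $c$ such that $\deg_{H'}\phi^*N\le c\deg_H\phi^*N$ for all $\phi$ and all nef $N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The varieties $(W,H)$ lie in finitely many flat projective families, and $J$ is determined by a subspace of $H^0(W,kH)$. So the triples $(W,H,J)$ lie in a family of finite type. Resolve a generic fiber together with its ideal, spread out, and use Noetherian induction on the base.

(2) Put $k=d(H')^d+1$. Siu's inequality shows that $k\rho^*H-H'$ is big, so we may take $c=k^{d-1}$.
\end{proof}

\section{Degrees of curves in spaces of stable maps}\label{sec:maps}
We begin with two identities on ruled surfaces. They are forms of the standard divisor relations for genus zero maps, cf.\ \cite{dJS17}.

Let $R\to B$ be a morphism from a smooth projective surface to a smooth curve, whose fibers are connected reduced nodal curves of arithmetic genus zero. Let $F$ be a fiber and $\sigma$ a section. A node $x$ of a fiber cuts that fiber into two subcurves. Let $E_x$ be the one that does not meet $\sigma$.

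\begin{lem}\label{lem:ruled}
Let $Q$ be an $\Rr$-divisor on $R$ with $q:=Q\cdot F>0$, and put $q_x:=Q\cdot E_x$. Then
\begin{align}
Q^2&=2q\,Q\cdot\sigma-q^2\sigma^2-\sum_xq_x^2,\label{eq:square}\\
K_{R/B}\cdot Q&=-\frac{Q^2}{q}+\sum_x\frac{q_x(q-q_x)}{q}.\label{eq:canonical}
\end{align}
In particular, if $Q$ is nef, then $K_{R/B}\cdot Q\ge-Q^2/q$.
\end{lem}
\begin{proof}
The classes $\sigma$, $F$ and $E_x$ form a basis of $N^1(R)$. Each $E_x$ is orthogonal to the other members of the basis, and $E_x^2=K_{R/B}\cdot E_x=-1$. Since $K_{R/B}\cdot\sigma=-\sigma^2$, we get
$$Q\equiv q\sigma+(Q\cdot\sigma-q\sigma^2)F-\sum q_xE_x,\qquad K_{R/B}\equiv-2\sigma+(\sigma^2)F+\sum E_x.$$
Both formulas follow. If $Q$ is nef, then $0\le q_x\le q$.
\end{proof}

Let $X$ be a projective variety, and $L$ an $\Rr$-Cartier $\Rr$-divisor with $\sys(X,L)\ge3$. Let $M=\overline M_{0,n}(X,\beta)$ be the projective coarse moduli space of $n$-pointed genus zero stable maps of class $\beta$ \cite{FP97}. On the universal curve over the moduli stack, consider
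$$P:=\omega+\sigma_1+\dots+\sigma_n+L.$$
Here $\omega$ is the relative dualizing class, the $\sigma_i$ are the markings, and pullbacks of $L$ are again denoted by $L$. The Deligne pairing $\langle P,P\rangle$, extended bilinearly, descends to an $\Rr$-Cartier class $\lambda$ on $M$. For a family over a smooth projective curve, the degree of $\lambda$ on the base equals $P^2$ on the total space. Classes of this kind are familiar from proofs of projectivity of moduli \cite{Cor93}. We need a lower bound that is independent of $X$.

\begin{prop}\label{prop:systole}
Fix $n\ge1$ and $b>0$. There is $\epsilon>0$, depending only on $n$ and $b$, such that $\sys(M,\lambda)\ge\epsilon$ whenever $\sys(X,L)\ge3$ and $\mu:=L\cdot\beta\le b$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We reduce to families whose general domain is smooth.

A stable map in $M$ has at most $b/3$ non-contracted components, and each has degree at most $b/3$ over its image. Every other component has at least three special points, and the dual graph is a tree. Hence the number of components and the order of the automorphism group are bounded.

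Let $B_0\subset M$ be a curve. Choose a finite cover $B\to B_0$, of degree $k$, by a smooth curve that carries a corresponding family. We may assume that the components and nodes of the geometric generic fiber are defined over $\mathbb C(B)$. Cutting along these nodes gives families of stable maps with smooth general domain, hence morphisms $B\to M_j:=\overline M_{0,n_j}(X,\beta_j)$. The numbers $n_j\ge1$ are bounded, $L\cdot\beta_j\le b$, and
$$k\,\lambda\cdot B_0=\sum_j\deg(\lambda_j|_B).$$
The fibers of the gluing morphism $\prod M_j\to M$ have at most $a$ points, with $a$ bounded, because a point of a fiber is determined by an ordered choice of nodes and branches. Thus some $B\to M_j$ is non-constant, and it has degree at least $k/a$ onto its image. It is therefore enough to treat curves $B_0$ whose general point has smooth domain.

\medskip
\noindent\textbf{Step 2}. Let $R\to B$ be the minimal resolution of the total space of the family. Its fibers are reduced and nodal, and $P=K_{R/B}+\sum\sigma_i+L$ satisfies $P^2=k\,\lambda\cdot B_0$. Its degree on a fiber is $p=\mu+n-2\ge1$. We show that $P$ is nef and that
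\begin{equation}\label{eq:lower}
2P^2\ge\sum_iL\cdot\sigma_i+P\cdot L.
\end{equation}

Let $C$ be a curve with $C^2<0$. If $C$ is vertical, then $P\cdot C\ge0$ by stability and the bound $\sys(X,L)\ge3$. If $C=\sigma_i$, then $P\cdot C=L\cdot\sigma_i\ge0$. Otherwise, adjunction and the Hurwitz formula give $K_{R/B}\cdot C\ge-C^2>0$, and again $P\cdot C\ge0$.

Suppose that $P$ is not nef. Take an ample $A$ and $t>0$ such that $Q=P+tA$ is nef but not ample. Since $Q$ is positive on all negative curves, the Hodge index theorem and the Nakai--Moishezon criterion force $Q^2=0$. Lemma \ref{lem:ruled} gives $K_{R/B}\cdot Q\ge0$. Then $0=Q^2\ge tQ\cdot A>0$, a contradiction.

Now Lemma \ref{lem:ruled} applies to $P$ and yields
$$P^2=K_{R/B}\cdot P+\sum_i L\cdot\sigma_i+P\cdot L\ge-P^2/p+\sum_i L\cdot\sigma_i+P\cdot L,$$
which implies \eqref{eq:lower}.

\medskip
\noindent\textbf{Step 3}. We dispose of two cases.

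The evaluation maps at the markings are defined on $M$. If one of them is non-constant on $B_0$, then some $L\cdot\sigma_i\ge3k$, and \eqref{eq:lower} gives $\lambda\cdot B_0\ge3/2$. So assume that they are all constant on $B_0$.

If $\mu=0$, then $B_0$ lies in $\overline M_{0,n}\times\{x\}$ for a point $x\in X$. There $\lambda$ is the ample Cartier class $\kappa_1$, so $\lambda\cdot B_0\ge1$.

\medskip
\noindent\textbf{Step 4}. It remains to treat the case where $\mu\ge3$ and every $\sigma_i$ is contracted in $X$.

Forget all markings but the first, stabilize, and let $R'\to B$ be the minimal resolution of the resulting family, with section $\sigma$. By stability, both sides of any node $x$ of a fiber have positive $L$-degree. So $\mu_x:=L\cdot E_x$ satisfies $3\le\mu_x\le\mu-3$. The numbers $L^2$ and $K_{R/B}\cdot L$ do not change when $R$ is replaced with $R'$, because $L$ comes from $X$. Using \eqref{eq:canonical} and then \eqref{eq:square} on $R'$, we find
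\begin{equation}\label{eq:psi}
P\cdot L=\Big(1-\frac1\mu\Big)L^2+\sum_x\frac{\mu_x(\mu-\mu_x)}{\mu}\ge\frac{L^2+\sum_x\mu_x^2}{\mu^2}=-\sigma^2.
\end{equation}
In particular $-\sigma^2\ge0$. This number is the degree on $B$ of a line bundle on the moduli stack, namely the pullback of the cotangent line bundle from the one-pointed stack. Let $e$ be a bounded common multiple of the orders of the automorphism groups. The $e$-th power of this line bundle descends to $M$, so $-\sigma^2\in\frac ke\Zz$. If $\sigma^2\ne0$, then \eqref{eq:lower} and \eqref{eq:psi} give $\lambda\cdot B_0\ge1/(2e)$.

Suppose that $\sigma^2=0$. The last equality in \eqref{eq:psi} shows that there are no nodes, so $R'$ is a $\Pp^1$-bundle. The map $R'\to X$ is non-constant on the fibers and contracts $\sigma$, which has square zero. Hence its image is a curve, and its fibers are pairwise disjoint and horizontal over $B$. After a finite base change, it contracts three disjoint sections. Then $R'\cong\Pp^1\times B$, and by the rigidity lemma the map factors through a finite morphism $\Pp^1\to X$. Each $\sigma_i$ has constant image in $X$, so its transform is a constant section. The general members of the original family are therefore isomorphic. This is impossible, as $B_0$ is a curve.
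\end{proof}

\section{Descent to bounded models}\label{sec:descent}

\subsection{Graphs with one-dimensional fibers}
If the graph of a rational map has fibers of dimension at most one, a single multiplier ideal resolves the map. The proof combines the local description of line bundles on such morphisms, cf.\ \cite[Section 3.4]{VdB04}, with the Koszul complex argument for Skoda's theorem \cite[Section 9.6]{Laz04}.

\begin{prop}\label{prop:curves}
Let $(V,H)$ be bounded, with $V$ smooth of dimension $d$. Let $\phi\colon V\dashrightarrow X$ be a rational map to a projective variety, and $L$ an $\Rr$-Cartier $\Rr$-divisor with $\sys(X,L)\ge3$ and $\deg_H\phi^*L$ bounded. Suppose that the fibers of the normalized graph $\pi\colon U\to V$ have dimension at most one. Then $\phi$ becomes a morphism on a bounded model.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We construct the model.

Let $Y\to U$ be a resolution, $\rho\colon Y\to V$ the induced map, $L_Y$ the pullback of $L$, and $L_V=\rho_*L_Y$. By the negativity lemma, $D:=\rho^*L_V-L_Y\ge0$. We choose $Y$ so that $D$ has simple normal crossing support. Put
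$$\mathcal F:=\Oo_Y(K_{Y/V}-\lfloor D\rfloor),\qquad J:=\rho_*\mathcal F\subset\Oo_V.$$
By Lemma \ref{lem:dominate}, $bH-L_V$ is ample for a bounded integer $b$. For $j\ge b$ we have
$$j\rho^*H-\lfloor D\rfloor=\rho^*(jH-L_V)+L_Y+\{D\}.$$
Kawamata--Viehweg vanishing, in its absolute and relative forms, gives $H^i(V,J(K_V+jH))=0$ for $i>0$. By Castelnuovo--Mumford regularity, $J(K_V+(b+d)H)$ is globally generated. As $(V,H)$ is bounded, so is $J(kH)$ for a bounded $k$. Lemma \ref{lem:models} gives a bounded model $V'\to V$ on which $J$ becomes invertible.

We claim that $V'\dashrightarrow U$ is a morphism. This can be checked over an \'etale neighborhood of each closed point $z\in V$. We may assume that $\pi^{-1}(z)$ has dimension one, since otherwise $\pi$ is an isomorphism near $z$. From now on we freely replace $V$ with a connected affine \'etale neighborhood of $z$.

\medskip
\noindent\textbf{Step 2}. We find a relatively ample Cartier divisor of small degree on $U$.

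Let $C_1,\dots,C_s$ be the components of $\pi^{-1}(z)$. Choose a general point $u_j\in C_j$, and $h_j\in\Oo_{U,u_j}$ restricting to a local parameter on $C_j$. The locus $(h_j=0)$ is quasi-finite over $V$ at $u_j$. After \'etale localization it has an open and closed part $A_j$ that is finite over $V$ and meets $\pi^{-1}(z)$ only in $u_j$. Then $A:=\sum A_j$ is an effective Cartier divisor on $U$, finite over $V$, with $A\cdot C_j=1$ for all $j$.

No $C_j$ is contracted in $X$, so $(L-2A)\cdot C_j\ge1$. After shrinking $V$, both $A$ and $L-2A$ are $\pi$-ample, and $\Oo_A(A)$ is trivial. Since $U$ is normal, $R^1\pi_*\Oo_U$ injects into $R^1\rho_*\Oo_Y=0$. So a generator of $\Oo_A(A)$ lifts to a section $s_1$ of $\Oo_U(A)$. Together with the section $s_0$ defining $A$, it generates $\Oo_U(A)$.

Write $s_1/s_0=g_1/g_0$ with $g_0,g_1$ regular on $V$, and let $I=(g_0,g_1)$. Then $I\Oo_U\cong\Oo_U(A)$. The morphism $U\to V\times\Pp^1$ given by $\pi$ and $(g_0:g_1)$ is finite, because $A$ is $\pi$-ample.

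\medskip
\noindent\textbf{Step 3}. We show that $I$ divides $J$, and conclude.

Put $\mathcal A=I\Oo_Y$. The generators $g_0,g_1$ give an exact sequence
$$0\to\mathcal F\otimes\mathcal A^{-2}\to(\mathcal F\otimes\mathcal A^{-1})^{\oplus2}\to\mathcal F\to0.$$
Over $V$, the first term is numerically the sum of $K_Y+\{D\}$ and the pullback of $L-2A$. Its $R^1\rho_*$ therefore vanishes. Hence $J=I\cdot J'$, where $J'$ is the fractional ideal $\rho_*(\mathcal F\otimes\mathcal A^{-1})$.

Since $J\Oo_{V'}$ is invertible, so is $I\Oo_{V'}$. Thus $(g_0:g_1)$ is a morphism on $V'$. The graph of $V'\dashrightarrow U$ is then finite and birational over the normal variety $V'$, hence isomorphic to it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:descent}}

\begin{proof}
We use induction on $d$. For $d=1$ the normalization of $W$ works, so let $d\ge2$.

\medskip
\noindent\textbf{Step 1}. We pass from $W$ to $V_0:=\Pp^1\times\Pp^{d-1}$.

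A general choice of $2+d$ sections of $H$ gives a dominant, generically finite rational map $g\colon W\dashrightarrow V_0$, say of degree $e$. Sending a general point to the image under $\phi$ of its fiber defines
$$\psi\colon V_0\dashrightarrow X':=\Sym^eX.$$
Let $N'$ be the $\Rr$-Cartier class on $X'$ whose pullback to $X^e$ is $\sum\mathrm{pr}_i^*N$. A non-constant map from a smooth projective curve $B$ to $X'$ determines an effective integral one-cycle on $B\times X$. Its pushforward to $X$ is non-zero and has $N$-degree $\deg N'|_B$. Thus $\sys(X',N')\ge\delta$.

Put $L=\frac3\delta N'$ and $b=3v/\delta$. Let $\mu$ and $\nu$ be the degrees of $\psi^*L$ on general curves $\Pp^1\times\{t\}$ and $\{y\}\times\ell$, where $\ell$ is a line. On a resolution of $g$, the pullbacks of $\Oo(1,0)$ and $\Oo(0,1)$ are moving parts of subsystems of $|H|$. Hence $\mu,\nu\le b$.

\medskip
\noindent\textbf{Step 2}. We apply the induction hypothesis on $\Pp^{d-1}$.

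Restricting $\psi$ to $\Pp^1\times\{t\}$ and marking $0,1,\infty$ gives a rational map
$$\tau\colon\Pp^{d-1}\dashrightarrow M:=\overline M_{0,3}(X',\beta),\qquad L\cdot\beta=\mu.$$
By Proposition \ref{prop:systole}, $\sys(M,\lambda)\ge\epsilon$ for some $\epsilon>0$ depending only on $b$.

Let $\ell$ be a general line. Choose a cover $B\to\ell$, of degree $k$, over which the restricted family extends to a family of stable maps. Let $R$ be the minimal resolution of its total space. Stabilizing the three-pointed domains gives a birational morphism $h\colon R\to\Pp^1\times B$. The class $h_*P$ has degree $\mu+1$ on $\Pp^1\times\{t\}$ and degree $k\nu$ on $\{y\}\times B$. As the $h$-exceptional curves span a negative definite lattice,
$$k\deg\tau^*\lambda=P^2\le(h_*P)^2=2(\mu+1)k\nu.$$
So $\deg\tau^*\lambda\le2b(b+1)$. Apply the induction hypothesis with the closure of the image of $\tau$ as the target. It shows that $\tau$ becomes a morphism on a bounded model $(T,H_T)$ of $\Pp^{d-1}$.

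\medskip
\noindent\textbf{Step 3}. We resolve $\psi$.

The variety $V=\Pp^1\times T$, polarized by $\Oo(1)\boxtimes H_T$, is a bounded model of $(V_0,\Oo(1,1))$. By Lemma \ref{lem:models}(2), $\psi^*L$ has bounded degree on it. The set
$$\{(y,t,x)\in\Pp^1\times T\times X'\mid x\text{ lies in the image of the stable map }\tau(t)\}$$
is closed, contains the graph of $V\dashrightarrow X'$, and has fibers of dimension at most one over $V$. By Proposition \ref{prop:curves}, $\psi$ becomes a morphism on a bounded model $(V',H')$ of $V_0$.

\medskip
\noindent\textbf{Step 4}. We return to $W$.

Both entries of the bidegree of the pushforward of $|H'|$ to $V_0$ are at most $(H')^d$. So $W\dashrightarrow V_0\dashrightarrow V'$ is given by sections of a bounded multiple of $H$. By Lemma \ref{lem:models}(1), it becomes a morphism on a bounded model $W'$ of $(W,H)$. We obtain a morphism $\theta\colon W'\to\Sym^eX$. The graph of $W'\dashrightarrow X$ lies in $\{(w,x)\mid x\in\Supp\theta(w)\}$, which is finite over $W'$. Since $W'$ is normal, $W'\dashrightarrow X$ is a morphism.
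\end{proof}

\section{Uniform very ampleness}\label{sec:ample}
In the next two statements, $X$ is any normal projective variety of dimension $d$, and $N$ is an ample $\Rr$-Cartier $\Rr$-divisor satisfying \eqref{eq:hyp}. We assume that either $N$ is a Weil divisor, or $N\ge0$ and its non-zero coefficients are at least $\delta$. We first place ourselves in the setting of Theorem \ref{thm:birkar}.

\begin{lem}\label{lem:birational}
There are bounded positive integers $c,m_0$ such that $K_X+G\sim_{\Rr}cN$ for some $G\ge0$, and $|m_0N|$ defines a birational map.
\end{lem}
\begin{proof}
We denote pullbacks of $N$ by $N$. Let $Z\to X$ be a resolution whose reduced exceptional divisor $E_Z$ has simple normal crossings. By \cite{BCHM10}, $Z$ has a minimal model $Y_0$ over $X$. Every $K_{Y_0}$-negative extremal ray is spanned by a curve $C$ with $-K_{Y_0}\cdot C\le2d$, and $C$ is not contracted over $X$. So $K_{Y_0}+sN$ is nef for $s=\lceil2d/\delta\rceil$, and $K_Z+sN$ is pseudo-effective.

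Choose an integer $c>d(v+s)$. Siu's inequality shows that $(c+s)N-(K_{Y_0}+sN)$ is big. Pushing forward to $X$, we get $G\ge0$ with $K_X+G\sim_{\Rr}cN$.

Let $(Y,\frac12E)$ be a minimal model of $(Z,\frac12E_Z)$ over $X$. Then $Y$ is $\Qq$-factorial and $\frac12$-lc, $E$ is the reduced exceptional divisor of $Y\to X$, and $K_Y+sN$ is pseudo-effective. Write $K_Y+G_Y$ for the pullback of $K_X+G$. The negativity lemma gives $G_Y\ge\frac12E$. Hence both $cN-K_Y$ and
$$(c+s)N-\tfrac12E\sim_{\Rr}(K_Y+sN)+(G_Y-\tfrac12E)$$
are pseudo-effective.

Put $S=0$ if $N$ is a Weil divisor on $X$. Otherwise let $S$ be the strict transform of $\Supp N$, so that $N\ge\delta S$ on $Y$. For $k=4(c+s)+\lceil2/\delta\rceil$, the divisor $kN-2(S+E)$ is pseudo-effective in both cases. Choose $R$ with support $S+E$ and coefficients in $[1,2)$ such that $kN-R$ is a Weil divisor on $Y$. Then $kN-R$ is pseudo-effective, and Theorem \ref{thm:birkar} applies to $kN$.
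\end{proof}

\begin{prop}\label{prop:resolution}
There are a resolution $f\colon W\to X$, with reduced exceptional divisor $E$, and a very ample divisor $H$ on $W$ such that $H^d$, $f^*N\cdot H^{d-1}$ and $E\cdot H^{d-1}$ are bounded.
\end{prop}
\begin{proof}
Let $W_0$ be the image of the map given by $|m_0N|$, with hyperplane class $H_0$. On a common resolution, $m_0N-H_0$ is linearly equivalent to an effective divisor. Therefore
$$1\le H_0^d\le m_0^dN^d\le m_0^dv,\qquad N\cdot H_0^{d-1}\le m_0^{d-1}v.$$
Theorem \ref{thm:descent}, applied to $W_0\dashrightarrow X$, gives a bounded model $(W,H)$ with a birational morphism $f\colon W\to X$. By Lemma \ref{lem:models}(2), $f^*N\cdot H^{d-1}$ is bounded.

Lemma \ref{lem:dominate} now bounds $H\cdot(f^*N)^{d-1}$. Since $N^d\ge m_0^{-d}$, Siu's inequality gives a bounded $c'$ such that $c'f^*N-A$ is big, where $A=2(2d+1)H$. Together with Lemma \ref{lem:birational}, this shows that
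$$(c+c')f^*N+E'-(K_W+E+A)$$
is big for some effective $f$-exceptional divisor $E'$. Hence $\vol(K_W+E+A)\le(c+c')^dv$, and Lemma \ref{lem:hmx} bounds $E\cdot H^{d-1}$.
\end{proof}

To pass from $W$ to $X$, we use the principle that a contraction with $R^1f_*\Oo_W=0$ deforms with its source, cf.\ \cite[Section 11]{KM92}. We then identify the deformed contractions with the given ones.

\begin{proof}[Proof of Theorem \ref{thm:polytope}]
We may assume that $\delta\le\min_ja_j$, so that Proposition \ref{prop:resolution} applies to $N(\bm a)$. Call $(X,D_1,\dots,D_r)$ \emph{admissible} if it satisfies the hypotheses of the theorem. Say that $(\Delta,m)$ \emph{works} for it if the conclusion holds.

\begin{claim}\label{claim:sub}
Every sequence $(X_i,D_{i,1},\dots,D_{i,r})$ of admissible tuples has an infinite subsequence for which a single $(\Delta,m)$ works.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:sub}]
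\noindent\textbf{Step 1}. We put the resolutions in one family.

Let $f_i\colon W_i\to X_i$ be given by Proposition \ref{prop:resolution}. Since $f_i^*N_i(\bm a)$ is effective of bounded degree, the strict transforms of the $D_{i,j}$ have bounded degree. So does the exceptional divisor. After passing to a subsequence, we obtain
\begin{itemize}
\item a smooth projective morphism $\mathcal W\to S$, with $S$ of finite type,
\item relative effective Cartier divisors $\mathcal D_1,\dots,\mathcal D_r$ and $\mathcal E_1,\dots,\mathcal E_t$, and
\item closed points $s_i\in S$ with $\mathcal W_{s_i}=W_i$,
\end{itemize}
such that $\mathcal D_j$ restricts to the strict transform of $D_{i,j}$, and the $\mathcal E_h$ restrict to the prime $f_i$-exceptional divisors $E_{i,h}$.

Replace $S$ with a minimal closed subset containing $s_i$ for infinitely many $i$, and discard the other indices. Then $S$ is integral, and each non-empty open subset contains $s_i$ for all but finitely many $i$.

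\medskip
\noindent\textbf{Step 2}. We spread out divisors from $X_1$.

The points $\bm u$ for which $N_1(\bm u)$ is $\Rr$-Cartier form a linear subspace defined over $\Qq$, and this subspace contains $\langle\bm a\rangle$. Choose a rational simplex $\Delta'$ around $\bm a$, with vertices $\bm u_l$, such that every $N_1(\bm u_l)$ is ample. Choose $k$ such that, for all $l$, the point $k\bm u_l$ is integral and $kN_1(\bm u_l)$ is a very ample Cartier divisor with vanishing $H^1$. There are integers $e_{l,h}$ such that
$$\mathcal L_l:=\sum_jku_{l,j}\mathcal D_j+\sum_he_{l,h}\mathcal E_h$$
restricts to $f_1^*(kN_1(\bm u_l))$ on $W_1$.

Since $R^1f_{1*}\Oo_{W_1}=0$, we have $H^1(W_1,\mathcal L_l|_{W_1})=0$. By cohomology and base change, all sections extend to a neighborhood of $s_1$. After shrinking $S$, each $\mathcal L_l$ is thus globally generated over $S$. Write $L_{i,l}=\mathcal L_l|_{W_i}$ and $L_i=\sum_lL_{i,l}$. Intersection numbers are constant in the family, so
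$$L_i^d>0,\qquad L_i^{d-1}\cdot E_{i,h}=0\quad\text{for all }h.$$
Hence $L_i$ defines a birational contraction $g_i\colon W_i\to X_i'$ for which every $E_{i,h}$ is exceptional.

\medskip
\noindent\textbf{Step 3}. We show that these divisors descend to $X_i$.

Write $\bm a=\sum_l\alpha_l\bm u_l$ with all $\alpha_l>0$. The divisor
$$F_i:=f_i^*N_i(\bm a)-\frac1k\sum_l\alpha_lL_{i,l}$$
is supported on the $E_{i,h}$, so it is exceptional for both $f_i$ and $g_i$. Moreover, $-F_i$ is $f_i$-nef and $F_i$ is $g_i$-nef. The negativity lemma gives $F_i\ge0$ and $F_i\le0$. Thus $F_i=0$.

It follows that each $L_{i,l}$ is numerically trivial on the fibers of $f_i$. Being globally generated, it is the pullback of a globally generated Cartier divisor on $X_i$, namely $kN_i(\bm u_l)$. Since $N_i(\bm a)$ is ample, $N_i(\bm u)$ is ample for all $\bm u$ in the relative interior of $\Delta'$.

\medskip
\noindent\textbf{Step 4}. We find a uniform very ample multiple.

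Take a rational simplex $\Delta$ around $\bm a$ in the relative interior of $\Delta'$, and let $\bm u$ be a vertex of $\Delta$. By Step 3, there are a positive integer $k'$ and a positive integral combination $\mathcal L$ of the $\mathcal L_l$ such that $\mathcal L|_{W_i}=f_i^*(k'N_i(\bm u))$ for all $i$.

Let $\gamma\colon\mathcal W\to\mathcal X$ be the contraction over $S$ defined by $\mathcal L$. Then $\mathcal L\sim\gamma^*\mathcal A$ for a relatively ample Cartier divisor $\mathcal A$. After shrinking $S$, the equality $\gamma_*\Oo_{\mathcal W}=\Oo_{\mathcal X}$ persists on fibers, and some multiple $k''\mathcal A$ is relatively very ample. As $N_i(\bm u)$ is ample, the fiber of $\gamma$ over $s_i$ is $f_i$. So $k'k''N_i(\bm u)$ is very ample for all but finitely many $i$. Let $m$ be a common multiple of these integers over the vertices of $\Delta$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm:polytope} continued}.
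There are only countably many pairs $(\Delta,m)$. Enumerate them. Suppose that, for every $i$, there is an admissible tuple for which none of the first $i$ pairs works. These tuples would form a sequence contradicting Claim \ref{claim:sub}. So there are finitely many pairs $(\Delta_j,m_j)$ such that one of them works for each admissible tuple.

Choose a rational simplex $\Delta\subset\bigcap_j\Delta_j$ around $\bm a$. For every $j$, each vertex $\bm u$ of $\Delta$ is a rational convex combination of the vertices of $\Delta_j$. Hence, for a fixed sufficiently divisible $m$, the divisor $mN(\bm u)$ is a sum of very ample divisors for every admissible tuple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:birational}, there is $D\in|m_0N|$ with $m_0$ bounded. It satisfies \eqref{eq:hyp} with $m_0^dv$ in place of $v$. Apply Theorem \ref{thm:polytope} with $r=1$, $\bm a=1$ and $D_1=D$. The rational envelope of $\bm a$ is a point, so a bounded multiple of $D$ is very ample.
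\end{proof}

\begin{rem}
The hypothesis on singularities enters only in Step 2 of Claim \ref{claim:sub}. So Theorems \ref{thm:main} and \ref{thm:polytope} hold whenever $R^1f_*\Oo_W=0$ for a resolution $f\colon W\to X$. For arbitrary normal varieties the bounded resolution of Proposition \ref{prop:resolution} still exists, but Example \ref{ex:sharp}(2) shows that the Cartier index can be unbounded.
\end{rem}

\end{document}
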